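# Spontaneous stochasticity and anomalous dissipation in Gaussian turbulence with finite correlation time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study transport by the incompressible Gaussian velocity field with Hölder exponent $h$ whose mode $k$ decorrelates at rate $|k|^z$. Time-independent fields are included. In dimension $d\ge3$ we prove that spontaneous stochasticity and anomalous dissipation occur if $2h+\max(1,z)<2$, and do not occur if $2h+\max(1,z)>2$. In the first phase we find the exact rate of pair separation. For $z\ne1$ we also identify its scaling limit, a diffusion given by a Taylor–Kubo formula. The Kolmogorov spectrum lies in this phase, and its typical squared separation grows like $t^6$. The field is fixed and contains no small parameter.

## 1. Introduction

### 1.1 The model

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized measure. Let $V$ be the centered Gaussian field with

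$$
\mathbb E[V(t,x)\otimes V(s,y)]=\sum_{k\in\mathbb Z^d\setminus0}\frac{P(k)}{|k|^{d+2h}}\,e^{ik\cdot(x-y)-\gamma|k|^z|t-s|},\qquad P(k)=I-\frac{k\otimes k}{|k|^2}. \tag{1.1}
$$

Here $0<h<1$, $z\ge0$ and $\gamma>0$. We also allow the *frozen* field, $\gamma=z=0$. **We assume that $d\ge3$, or that $d=2$ and $z>1$.**

This is the family of Fannjiang and Komorowski [FK], with $\alpha=1+h$ and $\beta=z/2$, and with their ultraviolet cutoff replaced by an infrared one. Kolmogorov scaling is $h=1/3$, $z=2/3$.

For $0<\kappa\le1$, consider two particles in $\mathbb R^d$:

$$
dX=V(t,X)\,dt+\sqrt{2\kappa}\,dB,\qquad dY=V(t,Y)\,dt+\sqrt{2\kappa}\,dB',\qquad X_0=Y_0=0 .
$$

The Brownian motions $B,B'$ and the field $V$ are independent. Put $R=Y-X$ and $U=V(0,0)$. For the solution of $\partial_t\theta+V\cdot\nabla\theta=\kappa\Delta\theta$ with deterministic datum $\theta_0$, put

$$
\mathcal D_\kappa(t)=\|\theta_0\|_{L^2}^2-\|\theta(t)\|_{L^2}^2=2\kappa\int_0^t\|\nabla\theta\|_{L^2}^2\,ds .
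$$

*Spontaneous stochasticity* means that $R_t$ does not tend to zero as $\kappa\to0$. *Anomalous dissipation* means the same for $\mathcal D_\kappa(t)$.

### 1.2 Previous results

The paper [FK] proves a one-particle Taylor–Kubo formula for spatially smooth fields in a weak-coupling limit. The phase diagram for particle pairs in the rough ensemble (1.1) was studied heuristically by Chaves, Gawędzki, Horvai, Kupiainen and Vergassola [C+]. Thomson and Devenish [TD] predicted that, in synthetic Kolmogorov turbulence, sweeping by large eddies replaces Richardson's $t^3$ law by $t^6$ for typical pairs; see also [EB]. The closest rigorous results are the following.

- Both phenomena are known for the white-in-time Kraichnan model [BGK, LR, DGP]. Fannjiang [F] recovered Kraichnan dynamics from colored fields in a white-noise limit.
- Anomalous dissipation is known for specially constructed fields, for example [CCS, AV, HR]. Fefferman and Mayboroda [FM] prove it, together with Richardson's law, for a random construction with small Kubo number in which large eddies carry the small ones.
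- Armstrong, Bou-Rabee and Kuusi [ABK] treat frozen random fields of negative regularity close to $-1$.
- Bagnara, Boutros, De Lellis and Mayboroda [BBDM] show that anomalous dissipation *fails* for nondegenerate continuous frozen random fields in dimension two, and for certain structured fields in higher dimensions.
- Colombo, Hess-Childs and Rowan [CHR] study frozen multiscale random fields, including Gaussian ones. For $h>1/2$ they prove uniqueness of trajectories away from the zeros of the field. For $h<1/2$ they bound the separation by $t^{(1-h)/(1-2h)-\varepsilon}$ and conjecture the exponent $1/(1-2h)$. They obtain nonuniqueness for special examples in $d\ge4$, in which one scale acts at a time. They have analogous results for time-refreshed fields.

To my knowledge, neither phenomenon had been proved for the field (1.1) itself.

### 1.3 Results

Set
$$\zeta=\max(1,z),\qquad \xi=2h+\zeta,\qquad \rho(t)=t^{1/(2-\xi)}\quad\text{when }\xi<2.$$
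Let $\Pi$ be the orthogonal projection onto $U^\perp$ if $z<1$, and the identity if $z\ge1$. Its rank $n$ is at least $2$.

**Theorem 1 (spontaneous stochasticity).** *Let $\xi<2$. For every $\varepsilon>0$ there are $K\ge1$ and $t_1\in(0,1]$ such that*
$$
\mathbb P\Big(\rho(t)/K\le|\Pi R_t|\le\sup_{s\le t}|R_s|\le K\rho(t)\Big)\ge1-\varepsilon
$$
*whenever $t\le t_1$ and $0<\kappa\le(\rho(t)/K)^\xi$. Almost surely, the equation $\dot x=V(t,x)$, $x(0)=0$, has more than one solution on every interval $[0,t]$, $t>0$.*

**Theorem 2 (anomalous dissipation).** *Let $\xi<2$.*

(a) *There is $c>0$ such that, for all $t\in(0,1]$, $0<\kappa\le c\rho(t)^\xi$ and $\theta_0\in L^2$,*
$$\mathbb E\,\mathcal D_\kappa(t)\ge c\sum_k\min\big(1,|k|^2\rho(t)^2\big)\,|\hat\theta_0(k)|^2 .$$

(b) *If $\theta_0\in H^1$ is not constant and $t>0$, then*
$$\lim_{\delta\to0}\limsup_{\kappa\to0}\mathbb P(\mathcal D_\kappa(t)\le\delta)=0.$$
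*In particular, along any sequence $\kappa_j\to0$, almost surely $\limsup_j\mathcal D_{\kappa_j}(t)>0$.*

For $\xi<2$ define the Taylor–Kubo tensor of velocity differences,

$$
a_U(r)=2c_\xi\int_{S^{d-1}}|\omega\cdot r|^\xi P(\omega)\,\nu_U(d\omega),\qquad
\nu_U(d\omega)=\begin{cases}2\pi\,\delta(\omega\cdot U)\,d\omega,&z<1,\\ 2\gamma\,(\gamma^2+(\omega\cdot U)^2)^{-1}d\omega,&z=1,\\ 2\gamma^{-1}d\omega,&z>1,\end{cases}
$$

where $d\omega$ is surface measure and $c_\xi=\int_0^\infty(1-\cos s)s^{-1-\xi}ds$.

**Theorem 3 (scaling limit).** *Let $\xi<2$ and $z\ne1$. As $T\to0$ and $\kappa/\rho(T)^\xi\to0$, the pair $\big(U,(R_{Tt}/\rho(T))_{0\le t\le1}\big)$ converges in law to $(U,Z)$. Given $U$, the process $Z$ is the continuous martingale, unique in law, with*
$$Z_0=0,\qquad\langle Z\rangle_t=\int_0^ta_U(Z_s)\,ds,\qquad\mathbb P(\Pi Z_t=0)=0\quad(t>0).$$
*Given $U$, the density of $\Pi Z_t$ is proportional to*
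$$\exp\Big(-\frac{|y|^{2-\xi}}{(2-\xi)^2Dt}\Big),$$
*where $2D=v\cdot a_U(v)v$ for any unit vector $v$ in the range of $\Pi$.*

**Theorem 4 (the other phase).** *Let $\xi>2$ and $t>0$. Then $\kappa^{-1/2}\sup_{s\le t}|R_s|$ is bounded in probability as $\kappa\to0$. Moreover $\mathbb E\,\mathcal D_\kappa(t)\to0$ for every $\theta_0\in L^2$.*

Theorems 1–3 are the main results. Theorem 4 is the counterpart for (1.1) of the uniqueness results of [CHR], and shows that the threshold is sharp.

For the Kolmogorov field, $\xi=5/3$ and $D=\mathrm{const}/|U|$. Thus $|R_t|^2$ is of order $(t/|U|)^6$, as predicted in [TD]. For the frozen field with $h<1/2$ we get $\rho(t)=t^{1/(1-2h)}$, the exponent conjectured in [CHR]. Our upper bound concerns vanishing-diffusivity trajectories, not all solutions of the ODE. The critical line $\xi=2$ and the case $d=2$, $z\le1$ are not treated.

**Outline.** A particle meets a new eddy of size $\ell$ after time about $\ell^\zeta$, either because the field has changed or because the particle has been swept past the old eddy. Sections 2 and 3 quantify this. Section 4 shows that only eddies of size close to $\rho(T)$ matter up to time $T$. Section 5 approximates $R$ by a martingale, with an error that gains a power of $T$. This gain is summable over scales, so in Section 6 a single barrier function carries the pair from separation zero to separation $\rho(t)$.

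The time-lag expansion is in the spirit of [KP]. Averaged fields and nonlinear Young estimates come from [CG], and were applied to sweeping in [CHR].

## 2. Preliminaries

### 2.1 Conventions

Constants may depend on the model, on auxiliary exponents and on the number $L$ of Section 3. They never depend on $\kappa$, on scales or on times. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm.

Given a small parameter $\ell$, we use three terms.

- $F\prec G$ means that $\|F\|_p\le C_{p,\varepsilon}\,\ell^{-\varepsilon}G$ for all $p<\infty$ and $\varepsilon>0$.
- $F$ is *negligible* if $F\prec\ell^N$ for all $N$.
- An event is *overwhelming* if the indicator of its complement is negligible.

The relation $\prec$ is preserved by maxima over $\ell^{-C}$ terms. From Section 4 on, the small parameter is $\rho$.

Let $\varphi_0$ be smooth, radial and nonincreasing, equal to $1$ on $|k|\le1$ and to $0$ on $|k|\ge2$. Put $\varphi(k)=\varphi_0(k)-\varphi_0(2k)$. For $\ell=1,\frac12,\frac14,\dots$, let $V_\ell$ be $V$ filtered by the multiplier $\varphi(\ell k)$. Then $V=\sum V_\ell$.

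Put $h'=\min(h,\zeta/2)$. Gaussian moment bounds and Kolmogorov's criterion give, on $[0,2]\times\mathbb T^d$,

$$
\sup|\nabla^jV_\ell|\prec\ell^{h-j},\qquad|V(t,x)-V(s,y)|\le C_\varepsilon(V)\big(|x-y|^{h-\varepsilon}+|t-s|^{h'/\zeta-\varepsilon}\big). \tag{2.1}
$$

Both $C_\varepsilon(V)$ and $\sup|V|$ have all moments.

If $\phi$ is smooth and supported in an annulus, integration by parts gives, for every $N$,

$$
\Big|\int\phi(\ell k)\,e^{ik\cdot x-\gamma|k|^z|t|}dk\Big|\lesssim\ell^{-d}\big(1+|x|/\ell+\gamma|t|/\ell^z\big)^{-N}. \tag{2.2}
$$

By Poisson summation, the corresponding sum over $\mathbb Z^d$ is the periodization of this integral in $x$.

The drift is bounded, so the particle equations have pathwise unique strong solutions [Ve]. We also use Lagrangian stationarity [PS]: for every $t$,

$$
\big(V(t+\cdot,X_t+\cdot),\,B_{t+\cdot}-B_t\big)\ \text{ has the law of }\ (V,B). \tag{2.3}
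$$

Indeed, by homogeneity this law does not depend on $X_0$. If $X_0$ is uniform on $\mathbb T^d$, then by incompressibility $X_t$ is uniform given $V$.

### 2.2 Unvisited eddies are fresh

**Lemma 5.** *Fix $j\ge0$ and a small $\varepsilon>0$, and let $t'\in[0,2]$. Consider either of the following situations.*

- (T) *$z\ge1$, $t'\ge t+\ell^{z-\varepsilon}$, $\mathcal H=\sigma(V(s,\cdot):s\le t)$, and $S=\mathbb T^d$.*
- (S) *$Q\subset\mathbb T^d$ is closed, $\mathcal H=\sigma(V|_{[0,2]\times Q})$, and $S=\{x:\operatorname{dist}(x,Q)\ge\ell^{1-\varepsilon}\}$.*

*Then $\sup_{x\in S}|\mathbb E[\nabla^jV_\ell(t',x)\mid\mathcal H]|$ is negligible, uniformly in $t,t',Q$.*

*Proof.* In case (T), the Markov property damps each mode of $V_\ell(t,\cdot)$ by a factor at most $\exp(-c\ell^{-\varepsilon})$.

In case (S), the conditional expectation is a smooth Gaussian field. By Sobolev's inequality on balls of radius $\ell$, it suffices to bound $\|\mathbb E[F\mid\mathcal H]\|_2$. Here $F$ is a component of any derivative of $V_\ell$ at a point $(t',x)$ with $\operatorname{dist}(x,Q)\ge\ell^{1-\varepsilon}/2$.

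The field $g(s,y)=\mathbb E[V(s,y)F]$ is divergence free and has mean zero. Hence $g=\operatorname{div}H$ for the antisymmetric matrix $H_{ab}=\Delta^{-1}(\partial_bg_a-\partial_ag_b)$.

Take a smooth cutoff $\chi$ that vanishes within distance $\ell^{1-\varepsilon}/8$ of $x$ and equals $1$ beyond distance $\ell^{1-\varepsilon}/4$. Then $\tilde g=\operatorname{div}(\chi H)$ is divergence free, has mean zero, and equals $g$ on $[0,2]\times Q$. By (2.2), all spatial derivatives of $\tilde g$ and $\partial_s\tilde g$ are $O(\ell^N)$ for every $N$.

The modes of $V$ are Ornstein–Uhlenbeck processes, so the Cameron–Martin norm satisfies

$$
\|\tilde g\|_{CM}^2\lesssim\sum_k|k|^{d+2h}\Big(|\hat{\tilde g}(0,k)|^2+\int_0^2\big|(\partial_s+\gamma|k|^z)\hat{\tilde g}(s,k)\big|^2ds\Big).
$$

In the frozen case $\tilde g$ is independent of time and the integral vanishes. In all cases $\|\tilde g\|_{CM}=O(\ell^N)$.

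For a finite sum $\Xi=\sum c_i\cdot V(s_i,y_i)$ with $y_i\in Q$,
$$|\mathbb E[F\Xi]|=\Big|\sum c_i\cdot\tilde g(s_i,y_i)\Big|\le\|\tilde g\|_{CM}\|\Xi\|_2 .$$
Since $\mathbb E[F\mid\mathcal H]$ is the projection of $F$ onto the closure of such sums, its norm is at most $\|\tilde g\|_{CM}$. ∎

Given a radius $r_0$, let $\mathcal F_t$ be generated by $B_s$, $X_s$ and $V(s,X_s+x)$ for $s\le t$ and $|x|\le r_0$. Let $\mathcal T_t\subset\mathbb R^d$ be the closed $r_0$-neighborhood of $X([0,t])$. In the two-particle version, we add the same objects for $Y$ to $\mathcal F_t$ and $\mathcal T_t$. Put $\tilde{\mathcal F}_t=\mathcal F_t\vee\sigma(B,B')$.

Fix a unit vector $\mathbf e$. We say that $(t',x)$ is *$(\ell,\varepsilon)$-ahead at time $t$* if one of the following holds:

- $z\ge1$ and $t'\ge t+\ell^{z-\varepsilon}$;
- $z<1$, $\mathcal T_t\cup\{x\}\subset(-1,1)^d$, and $\mathbf e\cdot x\ge\max_{y\in\mathcal T_t}\mathbf e\cdot y+2\ell^{1-\varepsilon}$.

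**Lemma 6.** *Let $t',t''\in[0,2]$ be deterministic, and let $x,x'$ be $\tilde{\mathcal F}_t$-measurable. Suppose that $(t',x)$ is $(\ell,\varepsilon)$-ahead on an event $G\in\tilde{\mathcal F}_t$. Let $F$ be a component of $\nabla^jV_\ell$, and $F'$ a component of $V$ or of some $V_{\ell'}$. Let $C_{FF'}$ be their deterministic covariance function. Then*
$$1_G\,\mathbb E[F(t',x)\mid\tilde{\mathcal F}_t]\quad\text{and}\quad1_G\Big(\mathbb E[F(t',x)F'(t'',x')\mid\tilde{\mathcal F}_t]-C_{FF'}(t',x;t'',x')\Big)$$
*are negligible.*

*Proof.* At deterministic points, Gaussian conditioning gives
$$\mathbb E[FF'\mid\mathcal H]-\mathbb E[FF']=\mathbb E[F\mid\mathcal H]\,\mathbb E[F'\mid\mathcal H]-\mathbb E\big[\mathbb E[F\mid\mathcal H]F'\big].$$
By Lemma 5, the supremum of this expression over $x\in S$ and all $x'$ is negligible. If $z\ge1$, then $\tilde{\mathcal F}_t\subset\mathcal H\vee\sigma(B,B')$ with $\mathcal H$ as in (T), and the tower property finishes the proof.

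Let $z<1$. For $a\in\ell\mathbb Z$ put
$$Q_a=[-1,1]^d\cap\{\mathbf e\cdot y\le a\},\qquad G_a=G\cap\Big\{a-\ell\le\max_{y\in\mathcal T_t}\mathbf e\cdot y<a\Big\}.$$
Let $\mathcal H_a$ be the $\sigma$-field of case (S) for $Q_a$.

Until they leave $Q_a$, the particles coincide with the strong solutions for the drift $V(s,\pi_a(\cdot))$, where $\pi_a$ is the nearest-point projection onto $Q_a$. Hence $\Xi1_{G_a}$ is $\mathcal H_a\vee\sigma(B,B')$-measurable, up to null sets, for every $\tilde{\mathcal F}_t$-measurable $\Xi$. So on $G_a$ we may first condition on $\mathcal H_a\vee\sigma(B,B')$.

On $G_a$, the torus distance from $x$ to $Q_a$ is at least $\ell^{1-\varepsilon}$. Apply case (S) and sum over the $O(1/\ell)$ relevant values of $a$. ∎

## 3. One particle and one scale

Fix $L\ge1$ and a signed coordinate vector $\mathbf e$. If $z<1$, set
$$\Omega_0=\{|U|\le L,\ \mathbf e\cdot U\ge2/L\},\qquad\sigma=\tfrac1{4L}\wedge\inf\{t:|V(t,X_t)-U|\ge1/L\}.$$
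If $z\ge1$, set $\Omega_0=\{|U|\le L\}$ and $\sigma=1$. Define $\sigma'$ in the same way from $Y$.

As $\mathbf e$ varies, the events $\Omega_0\in\mathcal F_0$ cover all but probability $O(L^{-d})$. **In Sections 3–5 and in Proposition 12, all norms, expectations and probabilities are restricted to $\Omega_0$.**

Put $\xi'=h+h'+\zeta$. If $\xi<2$, then $h'=h$ and $\xi'=\xi$. If $\xi>2$, then $\xi'>2$, because either $\xi'=\xi$ or $\xi'>2\zeta$.

**Proposition 7.** *For $j\ge0$, $|x|\le2\ell$ and $0\le s\le t\le1$,*
$$\int_{s\wedge\sigma}^{t\wedge\sigma}\nabla^jV_\ell(u,X_u+x)\,du\prec\ell^{-j}\Big(\ell^{\xi/2}(t-s)^{1/2}+\ell^{\xi'-1}(t-s)\Big).$$

*Proof.* Fix a small $\varepsilon>0$. We may assume that $\ell$ is small. Use the one-particle filtration with $r_0=\ell^{1-\varepsilon}$, and the time lag
$$w=\ell^{-2\varepsilon}\min(\ell^\zeta,\ell^2/\kappa).$$
The integrand is a convolution of $V$ with a kernel. By (2.2), truncating this kernel at radius $r_0/2$ causes a negligible error. Let $g_u$ be the truncated integrand. It is adapted, and $\sup|g|\prec\ell^{h-j}$.

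We claim that, for every $t\le1$,

$$
1_{t<\sigma}\,\mathbb E[g_{t+w}\mid\mathcal F_t]\prec\ell^{\xi'-1-j-4\varepsilon}. \tag{3.1}
$$

Put $U_t=V(t,X_t)$ and define the reference path

$$
\bar X_v=X_t+vU_t+\sqrt{2\kappa}\,(B_{t+v}-B_t). \tag{3.2}
$$

For $v\le w$ we have $X_{t+v}-X_t\prec\ell^{1-2\varepsilon}$. By (2.1), $V(t+v,X_{t+v})-U_t\prec\ell^{h'-2\varepsilon}$. Hence $X_{t+w}-\bar X_w\prec\ell^{\zeta+h'-4\varepsilon}$.

Replacing $g_{t+w}$ by $\nabla^jV_\ell(t+w,\bar X_w+x)$ therefore costs at most the right side of (3.1). We show that this new variable has negligible conditional mean on $\{t<\sigma\}$. There are three cases.

*Molecular diffusion: $\kappa\ge\ell^{2-\zeta}$.* Condition on $V$ and $\mathcal F_t$. Averaging over the Brownian increment applies $e^{\kappa w\Delta}$ to $\nabla^jV_\ell$. The result is negligible because $\kappa w=\ell^{2-2\varepsilon}$.

*Temporal decorrelation: $\kappa<\ell^{2-\zeta}$ and $z\ge1$.* Here $w=\ell^{z-2\varepsilon}$, so Lemma 6 applies.

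*Sweeping: $\kappa<\ell$ and $z<1$.* Here $w=\ell^{1-2\varepsilon}$ and $w/\kappa\ge\ell^{-2\varepsilon}$. With overwhelming probability,
$$\sqrt{2\kappa}\sup_{[0,2]}|B|\le\tfrac1{10},\qquad\sqrt{2\kappa}\,|B_{t+w}-B_u|\le\frac{t+w-u}{2L}\quad\text{for all }u\le t .$$
This event lies in $\tilde{\mathcal F}_t$. Before time $\sigma$, the drift has size at most $2L$ and its $\mathbf e$-component is at least $1/L$.

So on this event, if $t<\sigma$, the tube $\mathcal T_t$ and the point $\bar X_w+x$ lie in $(-1,1)^d$. Moreover $\mathbf e\cdot(\bar X_w-X_u)\ge w/(2L)\gg r_0$ for all $u\le t$. Lemma 6 applies again, and (3.1) follows.

Now put $\tilde g_u=1_{w\le u<\sigma+w}\,g_u$. Replacing $1_{u<\sigma}g_u$ by $\tilde g_u$ changes the integral over $[s,t]$ by at most $2\min(w,t-s)\sup|g|$. The integral of $\mathbb E[\tilde g_u\mid\mathcal F_{u-w}]$ is bounded by (3.1).

The remainders $\tilde g_u-\mathbb E[\tilde g_u\mid\mathcal F_{u-w}]$ are martingale differences along each progression $u=s+v+iw$. Apply Burkholder's inequality and integrate over $0\le v\le\min(w,t-s)$. Their contribution is
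$$\prec\ell^{h-j}(w(t-s))^{1/2}\le\ell^{\xi/2-j-\varepsilon}(t-s)^{1/2}.$$
Since $\varepsilon$ is arbitrary, the proof is complete. ∎

We need a pathwise form of this estimate. Fix $T\le1$ and $0<\iota<1/8$. On subintervals of $[0,T]$ define
$$[f]_+=\sup_{s<t}\frac{|f_t-f_s|}{((t-s)/T)^{1/2+2\iota}},\qquad[f]_-=\sup_{s<t}\frac{|f_t-f_s|}{((t-s)/T)^{1/2-\iota}}.$$
Let $A^\ell_t(x)=\int_0^tV_\ell(u,X_u+x)\,du$. With seminorms taken on $[0,T]$, put
$$N_\ell=[A^\ell(0)]_++\ell\sup_{|x|\le\ell}[\nabla A^\ell(x)]_+ .$$
Define $N'_\ell$ in the same way from $Y$.

The integral in Proposition 7 is also $\prec\ell^{h-j}(t-s)$, and
$$\min(\ell^{\xi/2}u^{1/2},\ell^hu)\le\ell^{\xi/2-3\zeta\iota}u^{1/2+3\iota}.$$
Sobolev's inequality in $x$ and Kolmogorov's criterion in $t$ therefore give

$$
1_{\sigma\ge T}\,N_\ell\prec\ell^{-3\zeta\iota}\big(\ell^{\xi/2}T^{1/2}+\ell^{\xi'-1}T\big). \tag{3.3}
$$

Write
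$$R=\sqrt{2\kappa}(B'-B)+\sum_\ell I^\ell,\qquad I^\ell_t=\int_0^t\big(V_\ell(u,Y_u)-V_\ell(u,X_u)\big)du .$$
On any interval $J\subset[0,T]$ we have the deterministic bounds

$$
[I^\ell]_+\le N_\ell+N'_\ell,\qquad\text{and}\qquad[I^\ell]_+\le C_\iota\,\frac{N_\ell}{\ell}\Big(\sup_J|R|+[R]_-\Big)\quad\text{if }\sup_J|R|\le\ell. \tag{3.4}
$$

The first is immediate. For the second, write $A_{s,t}=A^\ell_t-A^\ell_s$. The increments of $I^\ell$ are limits of Riemann sums of $\Gamma_{s,t}=A_{s,t}(R_s)-A_{s,t}(0)$. For $s<u<t$,
$$|\Gamma_{s,t}-\Gamma_{s,u}-\Gamma_{u,t}|=|A_{u,t}(R_s)-A_{u,t}(R_u)|\le\frac{N_\ell}{\ell}\,[R]_-\Big(\frac{t-s}T\Big)^{1+\iota}.$$
Summing over successive dyadic refinements of $[s,t]$ proves the bound.

## 4. Reduction to a band of scales

In Sections 4 and 5 we assume that
$$\xi<2,\qquad T\text{ is small},\qquad\rho=\rho(T),\qquad\kappa\le\rho^\xi .$$
Thus $T\rho^\xi=\rho^2$ and $\kappa T\le\rho^2$. By (2.1), with $c_0=h(2-\xi)/\zeta\le h$,

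$$
\sup_{t\le T}\big(|V(t,X_t)-U|+|V(t,Y_t)-U|\big)\prec\rho^{c_0}. \tag{4.1}
$$

In particular, the event $\{\sigma\wedge\sigma'>T\}$ is overwhelming. For small $\eta>0$, the *band* is the set of scales $\rho^{1+\eta}\le\ell\le\rho^{1-\eta}$.

**Lemma 8.** *We have $\sup_{t\le T}|R_t|\prec\rho$. For each small $\eta>0$ there is $c>0$ such that*
$$\sum_{\ell\notin\text{band}}\ \sup_{t\le T}|I^\ell_t|\prec\rho^{1+c}.$$

*Proof.* The bracket in (3.3) equals $\rho\big((\ell/\rho)^{\xi/2}+(\ell/\rho)^{\xi-1}\big)$. Both exponents lie in $(0,1)$.

Take a small $\eta_0>0$, put $\ell_0=\rho^{1-\eta_0}$, and take $\iota\ll\eta_0$. On $\{\sigma\wedge\sigma'>T\}$, summing geometric series gives
$$\sqrt{2\kappa}[B'-B]_-+\sum_{\ell<\ell_0}(N_\ell+N'_\ell)\prec\rho^{1-\eta_0\xi/2-C\iota},\qquad C_\iota\sum_{\ell\ge\ell_0}\frac{N_\ell}\ell\prec\rho^{\eta_0(1-\xi/2)-C\iota}.$$
With overwhelming probability, these quantities are at most $\ell_0/4$ and $1/4$ respectively.

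Let $J$ run from $0$ to the first time at which $|R|=\ell_0$, or to $T$ if that comes first. Since $\sup_J|R|\le[R]_-$, the bounds (3.4) give
$$[R]_-\le\ell_0/4+[R]_-/2\quad\text{on }J.$$
Hence $[R]_-\le\ell_0/2$, and so $J=[0,T]$. The exceptional event contributes negligibly, because $\sup|R|$ and $\sum_\ell\sup|I^\ell|$ have bounded moments. As $\eta_0$ is arbitrary, the first claim follows.

For the second claim take $\eta_0\ll\eta$. By (3.3) and (3.4), the scales below the band contribute $\prec\rho^{1+\eta(\xi-1)-C\iota}$. Those above it contribute $\prec\ell_0\,\rho^{\eta(1-\xi/2)-C\iota}$. ∎

## 5. Martingale approximation

**Proposition 9.** *There is $c>0$ with the following property. There exist a uniform partition $t_i=i\tau$ of $[0,T]$ with $\tau\le T\rho^c$, a two-particle filtration $\mathcal F_t$, and an $\mathcal F_{t_i}$-martingale $M_i$ with $M_0=0$. With $m_i=M_{i+1}-M_i$, they satisfy:*

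1. $\max_i\sup\{|R_t-M_i|:t\in[0,T],\ |t-t_i|\le\tau\}\prec\rho^{1+c}$;
2. $\mathbb E[m_i\otimes m_i\mid\mathcal F_{t_i}]-\tau\big(a_U(R_{t_i})+4\kappa I\big)\prec\tau\rho^{\xi+c}$;
3. $|m_i|^3\prec(\tau/T)\,\rho^{3+c}$.

*Proof.* Choose $\delta>0$ small in terms of $h$ and $z$, and then $\eta\ll\delta$. Set
$$r_0=\rho^{1-2\eta},\qquad w=\rho^{\zeta(1-3\eta)},\qquad\tau\asymp w\rho^{-\delta}\ \text{ with }T/\tau\in\mathbb N .$$
Write $F\preceq G$ if $F\prec\rho^{-C\eta}G$ for some $C$ independent of $\eta$ and $\delta$.

Let $W$ be the sum of the $V_\ell$ over the band, and let $\Phi$ be its multiplier. Then
$$\sup|\nabla^jW|\preceq\rho^{h-j},\qquad\tau\preceq\rho^{\zeta-\delta},\qquad\tau/T\preceq\rho^{2h-\delta}.$$
Let $g_u$ be $W(u,Y_u)-W(u,X_u)$ with the convolution kernel truncated at radius $r_0$. This process is adapted, and the truncation error is negligible.

**Step 1: the relevant points are ahead.** Let $t\le T$ and $w\le v\le\tau$. Let $U'$ be one of $U$, $V(t,X_t)$, $V(t,Y_t)$. We claim that, on an overwhelming event in $\tilde{\mathcal F}_t$, every point $(t+v,x)$ with
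$$|x-X_t-vU'|\le3\rho^{1-\eta}$$
is $(\ell,\eta)$-ahead for all $\ell$ in the band.

For $z\ge1$ this follows from $w\ge\ell^{z-\eta}$. For $z<1$ use the event
$$t<\sigma\wedge\sigma',\qquad\sup_{[0,t]}|R|\le\rho^{1-\eta},\qquad\sqrt{2\kappa}\sup_{[0,2T]}(|B|+|B'|)\le\rho^{1-\eta}.$$
On it, $\mathcal T_t$ and $x$ lie in $(-1,1)^d$. We have $\mathbf e\cdot(y-X_t)\lesssim\rho^{1-2\eta}$ for $y\in\mathcal T_t$, while $\mathbf e\cdot(x-X_t)\gtrsim\rho^{1-3\eta}$. Since $\ell^{1-\eta}\le\rho^{1-2\eta}$, the claim follows. It justifies each use of Lemma 6 below.

**Step 2: the drift vanishes to leading order.** We show that

$$
\mathbb E[g_{t+w}\mid\mathcal F_t]\preceq\rho^{\xi-1+h^2}. \tag{5.1}
$$

With $\bar X$ as in (3.2), write $X_{t+w}=\bar X_w+E_1+E_2$, where
$$E_1=\int_0^w\big(V(t+v,\bar X_v)-U_t\big)dv,\qquad E_2=\int_0^w\big(V(t+v,X_{t+v})-V(t+v,\bar X_v)\big)dv .$$
By (2.1), both $E_1$ and $\sup_{v\le w}|X_{t+v}-\bar X_v|$ are $\preceq\rho^{\zeta+h}$. Using (2.1) again,
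$$E_2\preceq\rho^{\zeta+h(\zeta+h)}\le\rho^{\zeta+h+h^2}.$$
Taylor's formula gives
$$W(t+w,X_{t+w})-W(t+w,\bar X_w)-(E_1\cdot\nabla)W(t+w,\bar X_w)\preceq\rho^{\xi-1+h^2}+\rho^{3h+2\zeta-2}\lesssim\rho^{\xi-1+h^2}.$$

Now condition on $\tilde{\mathcal F}_t$. By Lemma 6, $W(t+w,\bar X_w)$ and $(U_t\cdot\nabla)W(t+w,\bar X_w)$ have negligible conditional means.

The remaining term is an integral of products of $V$ and $\nabla W$. Up to a negligible error, its conditional mean is an integral of the covariance $\sum_a\mathbb E[V^a(t'',x')\,\partial_aW(t',x)]$, where $V^a$ is the $a$-th component. This covariance vanishes identically because $P(k)k=0$. The same argument applies to $Y$, which proves (5.1).

**Step 3: the martingale.** Let $b_i$ be the increment of $\sqrt{2\kappa}(B'-B)$ over $[t_i,t_{i+1}]$. Put
$$S_i=\int_{t_i+w}^{t_{i+1}}g_u\,du,\qquad S_i'=\int_{t_i}^{t_i+w}g_u\,du,\qquad m_i=S_i-\mathbb E[S_i\mid\mathcal F_{t_i}]+b_i .$$
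Then
$$m_i\preceq\tau\rho^h\preceq\rho^{1-\delta/2}(\tau/T)^{1/2}.$$
Hence $|m_i|^3\preceq(\tau/T)\rho^{3+h-2\delta}$, which gives assertion 3.

By (5.1),
$$\sum_i|\mathbb E[S_i\mid\mathcal F_{t_i}]|+\sum_{i\ge1}|\mathbb E[S'_i\mid\mathcal F_{t_i-w}]|\preceq T\rho^{\xi-1+h^2}=\rho^{1+h^2}.$$
The variable $S'_i$ is $\mathcal F_{t_{i+1}-w}$-measurable, so the centered $S'_i$, $i\ge1$, are martingale differences. By the Doob and Burkholder inequalities, their maximal partial sum is
$$\preceq(T/\tau)^{1/2}w\rho^h\preceq\rho^{1+\delta/2}.$$
The term $S'_0$ obeys the same bound. Within one block, $\int g$ and the noise vary by $\preceq\rho^{1+h-\delta}$. Together with Lemma 8, these estimates prove assertion 1.

**Step 4: the covariance.** Write $t=t_i$ and
$$S^0=\int_w^\tau\big(W(t+v,Y_t+vU)-W(t+v,X_t+vU)\big)dv .$$
By (4.1), the particles deviate from these straight lines by $\preceq\rho^{1+c_0-\delta}$. With (5.1) this gives
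$$m_i-S^0-b_i\preceq\tau\rho^{h+c_0-\delta}.$$
Replacing $m_i$ by $S^0+b_i$ in $m_i\otimes m_i$ thus costs $\preceq\tau\rho^{\xi+c_0-2\delta}$.

The increment $b_i$ is independent of $(V,\mathcal F_t)$. It contributes $4\kappa\tau I$ and no cross term.

By Lemma 6, $\mathbb E[S^0\otimes S^0\mid\mathcal F_t]$ equals $\int_w^\tau\!\int_w^\tau C(v-v')\,dv\,dv'$ up to a negligible error, where
$$C(v)=2\sum_k\Phi(k)^2|k|^{-d-2h}P(k)\,(1-\cos k\cdot R_t)\,e^{ivk\cdot U-\gamma|k|^z|v|}.$$
We may work on the overwhelming event $|R_t|\le\rho^{1-\eta}$. By (2.2), replacing the sum by an integral costs a negligible error.

If $z<1$, delete the term $\gamma|k|^z|v|$ from the exponent. If $z>1$, delete $ivk\cdot U$. In either case the deleted term is $\preceq\rho^{|1-z|-\delta}$, so the double integral changes by $\preceq\tau\rho^{\xi+|1-z|-2\delta}$. If $z=1$, delete nothing.

Call the resulting function $\bar C(v)$, $v\in\mathbb R$. It is $\preceq\rho^{2h}$. By (2.2), $\int_{|v|\ge w}(1+|v|)|\bar C(v)|\,dv$ is negligible; for $z<1$ this uses $|U|\ge2/L$. Therefore
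$$\int_w^\tau\!\!\int_w^\tau\bar C(v-v')\,dv\,dv'-\tau\int_{\mathbb R}\bar C\preceq w^2\rho^{2h}\preceq\tau\rho^{\xi+\delta}.$$

Integrating in $v$ and using polar coordinates $k=s\omega$, we find
$$\int_{\mathbb R}\bar C=2\int_{S^{d-1}}P(\omega)\,\nu_U(d\omega)\int_0^\infty\Phi(s\omega)^2\,\big(1-\cos(s\,\omega\cdot R_t)\big)\,s^{-1-\xi}\,ds .$$
With $\Phi$ replaced by $1$, this is $a_U(R_t)$. By Lemma 8, the replacement costs
$$\lesssim|R_t|^2\rho^{-(1-\eta)(2-\xi)}+\rho^{(1+\eta)\xi}\prec\rho^{\xi+\eta(2-\xi)}.$$
This last bound carries no factor $\rho^{-C\eta}$. Every other error gains a fixed power of $\rho$ that exceeds $C\eta$. This proves assertion 2. ∎

Define $\mathcal L=\frac12a_U(r):\nabla^2+2\kappa\Delta$.

**Corollary 10.** (a) $\big\|\sup_{t\le T}|R_t|\big\|_4\lesssim\rho$.

(b) *Let $0\le s\le t\le T$, and let $\psi(u,r)$ be a function on $[s,t]\times\mathbb R^d$ that may depend on $U$. Suppose that $|\partial_u^i\nabla^j\psi|\le\Lambda T^{-i}\rho^{-j}$ whenever $i\le1$, $j\le3$ and $i+j\ge1$. Then*
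$$\Big|\mathbb E\Big[\psi(t,R_t)-\psi(s,R_s)-\int_s^t(\partial_u+\mathcal L)\psi(u,R_u)\,du\Big]\Big|\lesssim\Lambda\rho^c .$$

*Proof.* (a) Let $x=\|\sup|R|\|_4/\rho$, which is finite. The Burkholder–Rosenthal inequality states that
$$\mathbb E\max_i|M_i|^4\lesssim\mathbb E\Big(\sum\mathbb E[|m_i|^2\mid\mathcal F_{t_i}]\Big)^2+\sum\mathbb E|m_i|^4 .$$
Since $|a_U(r)|\lesssim|r|^\xi$, Proposition 9 gives $x^4\lesssim1+x^{2\xi}$. As $\xi<2$, this bounds $x$.

(b) Expand $\psi(t_{i+1},M_{i+1})-\psi(t_i,M_i)$ to second order in $m_i$, and sum over the blocks inside $[s,t]$. The linear terms have mean zero. Assertion 2 evaluates the quadratic terms, and assertion 3 bounds the remainders.

Assertion 1 lets us replace $M_i$ by $R_u$ within each block. Here we use part (a) and the bound
$$|a_U(r)-a_U(r')|\lesssim(|r|+|r'|)^{\xi-1}|r-r'|.$$
The two incomplete end blocks cost $O(\Lambda\rho^c)$, after decreasing $c$. ∎

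## 6. Proof of Theorem 1

Write $y=\Pi r$ and $\hat y=y/|y|$.

**Lemma 11.** *On $\Omega_0$ we have $a_U(r)\asymp|y|^\xi I$. There are $q\in(0,1]$ and $c_1,c_2>0$ such that*
$$\mathcal L\langle y\rangle^{-q}\le-c_2\langle y\rangle^{\xi-2-q},\qquad\text{where }\langle y\rangle=(|y|^2+r_\kappa^2)^{1/2},\quad r_\kappa=(\kappa/c_1)^{1/\xi}.$$

*Proof.* The measure $\nu_U$ is comparable to the uniform measure on the unit sphere of the range of $\Pi$. This sphere has dimension $n-1\ge1$. For a unit vector $v$, the function $v\cdot P(\omega)v$ vanishes at no more than two of its points. The first claim follows by compactness.

Put $m=2c_\xi\int|\omega\cdot y|^\xi\,\nu_U(d\omega)\asymp|y|^\xi$. Then
$$\operatorname{tr}(\Pi a_U)=(n-1)m,\qquad\hat y\cdot a_U\hat y=(1-p)m,$$
where $p$ is the average of $(\omega\cdot\hat y)^2$ with weight $|\omega\cdot y|^\xi\nu_U$.

If $z\ne1$, then $\nu_U$ is uniform on its sphere, and a beta integral gives $p=(1+\xi)/(n+\xi)$. Thus

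$$
\operatorname{tr}(\Pi a_U)=(n+\xi)\,\hat y\cdot a_U\hat y,\qquad n+\xi>3. \tag{6.1}
$$

If $z=1$, then $n-1\ge2$ and $p$ is bounded below. In both cases, for some $q\in(0,1]$,
$$\operatorname{tr}(\Pi a_U)-(q+2)\,\hat y\cdot a_U\hat y\gtrsim|y|^\xi .$$

For $f=\langle y\rangle^{-q}$ we have
$$\nabla^2f=q\langle y\rangle^{-q-2}\Big((q+2)\frac{y\otimes y}{\langle y\rangle^2}-\Pi\Big).$$
Hence $\frac12a_U:\nabla^2f\le-c_3|y|^\xi\langle y\rangle^{-q-2}$, with $c_3>0$ independent of $r_\kappa$. Also $\Delta f\le\langle y\rangle^{-q-2}$ everywhere, and $\Delta f\le-\frac q2\langle y\rangle^{-q-2}$ when $|y|\le r_\kappa$. Take $c_1=c_3/4$, and treat $|y|\le r_\kappa$ and $|y|\ge r_\kappa$ separately. ∎

**Proposition 12.** *There is $c>0$ such that, for small $t$, $0<\mu\le1$ and $\kappa\le(\mu\rho(t))^\xi$,*
$$\mathbb P\big(\Omega_0,\ |\Pi R_t|\le\mu\rho(t)\big)\lesssim\mu^q+\mu^{-3}t^c .$$

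*Proof.* Define $t_\kappa\le t$ by $\rho(t_\kappa)^\xi=\kappa$. Let $6\delta$ be the exponent in Corollary 10(b). For $0\le u\le t$ write $s=u+t_\kappa$, and define
$$\lambda(u)=\mu\,\rho(s)\Big(\frac{\rho(s)}{\rho(t)}\Big)^\delta,\qquad\psi(u,r)=\frac{\lambda^q}{(\lambda^2+\langle y\rangle^2)^{q/2}}.$$

We have $\psi=\chi(F)$, where $F=(\lambda/\langle y\rangle)^q$ and $\chi(F)=F(1+F^{2/q})^{-q/2}$. Since $\chi'=(1+F^{2/q})^{-q/2-1}$, the function $\chi$ is concave and $0\le\chi'\le1$. Lemma 11 gives
$$(\partial_u+\mathcal L)\psi\le\chi'(F)\,F\,\Big(\frac Cs-c_2\langle y\rangle^{\xi-2}\Big).$$
The right side is positive only if $\langle y\rangle\gtrsim\rho(s)$. Therefore, for all $r$,
$$(\partial_u+\mathcal L)\psi\le\frac{C\mu^q}s\Big(\frac{\rho(s)}{\rho(t)}\Big)^{\delta q}.$$
The integral of this bound over $0\le u\le t$ is $O(\mu^q)$, uniformly in $\kappa$. Also $\psi(0,0)\le(\lambda(0)/r_\kappa)^q\lesssim\mu^q$.

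Split $[0,t]$ into the intervals on which $T/2\le s\le T$, where $T=2^jt_\kappa\le4t$ and $j\ge1$. Each such interval lies in $[0,T]$, and $\kappa\le\rho(T)^\xi$. On it,
$$|\partial_u^i\nabla^l\psi|\lesssim T^{-i}\lambda^{-l}\quad(i\le1,\ l\le3),\qquad\lambda\gtrsim\mu\rho(T)^{1+\delta}.$$
So Corollary 10(b) applies with $\Lambda\lesssim\mu^{-3}\rho(T)^{-3\delta}$. The errors are $O(\mu^{-3}\rho(T)^{3\delta})$, and they form a geometric series. Adding the intervals, we obtain
$$\mathbb E\,\psi(t,R_t)\lesssim\mu^q+\mu^{-3}\rho(t)^{3\delta}.$$

Finally, $\lambda(t)\ge\mu\rho(t)\gtrsim r_\kappa$. Hence $\psi(t,r)\gtrsim1$ when $|y|\le\mu\rho(t)$. ∎

To prove Theorem 1, first choose $L$ so that the events $\Omega_0$ cover probability at least $1-\varepsilon/2$. Then choose $K=1/\mu$ large, and finally $t_1$ small. Proposition 12 and Corollary 10(a) give the two bounds.

Suppose that, for a given $V$, the ODE has a unique solution on $[0,t']$. By the Arzelà–Ascoli theorem, $X$ and $Y$ both converge to it as $\kappa\to0$. So $R_t\to0$ in conditional probability for all $t\le t'$. By the lower bound just proved, such fields $V$ have probability at most $\varepsilon$, for every $\varepsilon>0$. Taking $t'$ rational completes the proof. ∎

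## 7. Proof of Theorem 2

We use the fluctuation–dissipation relation of [DE]. Start both particles at one point, uniform on $\mathbb T^d$ and independent of everything else. Given $V$, each particle remains uniform. By homogeneity, $R_t$ has the same law as before, and under $\mathbb P$ it is independent of $X_t\in\mathbb T^d$.

The Feynman–Kac formula represents $\theta(t,x)$ as the mean of $\theta_0$ at the endpoint of the diffusion with drift $-V(t-\cdot,\cdot)$ started at $x$. Thus $\mathcal D_\kappa(t)$ is the integral over $x$ of the corresponding variance. The reversed drift has the law of $V$. Hence, for each fixed $t$,

$$
\mathcal D_\kappa(t)\overset{\rm law}=\tfrac12\,\mathbb E\big[|\theta_0(Y_t)-\theta_0(X_t)|^2\,\big|\,V\big]. \tag{7.1}
$$

Taking expectations gives

$$
\mathbb E\,\mathcal D_\kappa(t)=\sum_kf_k(t)\,|\hat\theta_0(k)|^2,\qquad f_k(t)=\mathbb E(1-\cos k\cdot R_t). \tag{7.2}
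$$

Each $f_k$ is nondecreasing, since it is the mean dissipation of $\sqrt2\cos(k\cdot x)$.

**Part (a).** Take $K$ and $t_1$ from Theorem 1 with $\varepsilon=1/2$. If $c$ is small, the hypothesis implies $\kappa\le(\rho(t\wedge t_1)/K)^\xi$. Given $k\ne0$, define $s\le t$ by
$$\rho(s)=\min\big(\rho(t\wedge t_1),\,1/(K|k|)\big).$$

Suppose first that $\kappa\le(\rho(s)/K)^\xi$. The law of $R_s$ is invariant under signed permutations of the coordinates. By Theorem 1,
$$f_k(t)\ge f_k(s)\gtrsim\mathbb E\big[(k\cdot R_s)^2;\,|R_s|\le K\rho(s)\big]=\frac{|k|^2}d\,\mathbb E\big[|R_s|^2;\,|R_s|\le K\rho(s)\big]\gtrsim|k|^2\rho(s)^2 .$$
This is $\gtrsim\min(1,|k|^2\rho(t)^2)$.

Otherwise $|k|\rho_\kappa\ge K^{-2}$, where $\rho_\kappa=\rho(t_\kappa)=(\kappa t_\kappa)^{1/2}$ and $t_\kappa\le t$. Nash's estimate [N] bounds the transition density at time $u$ by $C_d(\kappa u)^{-d/2}$, for any bounded divergence-free drift. So $R_{t_\kappa}$ has density $O(\rho_\kappa^{-d})$.

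By Corollary 10(a), $|R_{t_\kappa}|\le K'\rho_\kappa$ with probability at least $1/2$, for some constant $K'$. The set
$$\{r:|r|\le K'\rho_\kappa,\ 1-\cos k\cdot r\le\delta\}$$
has volume $O(\sqrt\delta\,\rho_\kappa^d)$. Taking $\delta$ small gives $f_k(t)\ge f_k(t_\kappa)\gtrsim1$. Now (7.2) proves (a).

**Part (b).** We first show that $R$ does not concentrate near a fixed hyperplane. Given $\varepsilon>0$, there is $\mu>0$ such that, for all small $T$ and all $\kappa\le\kappa_0(T)$,

$$
\sup_{|v|=1}\ \frac2T\int_{T/2}^T\mathbb P\big(|v\cdot R_s|\le\mu\rho\big)\,ds\le\varepsilon,\qquad\rho=\rho(T). \tag{7.3}
$$

By Theorem 1, we can choose $L$ and $K$ so that, for each $s\in[T/2,T]$, the following holds with probability at least $1-\varepsilon/2$: one of the events $\Omega_0$ occurs, and $|\Pi R_s|\ge\rho/K$.

Apply Corollary 10 on $[0,T]$ to the convex function $\psi(r)=((v\cdot r/\rho)^2+\mu^2)^{1/2}$, for which $\Lambda\lesssim\mu^{-2}$. This gives
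$$\mathbb E\Big[1_{\Omega_0}\int_0^T\mathcal L\psi(R_s)\,ds\Big]\lesssim1+\mu^{-2}\rho^c .$$
We have $\mathcal L\psi\ge0$ everywhere. By Lemma 11, $\mathcal L\psi\gtrsim K^{-\xi}/(\mu T)$ when $|v\cdot r|\le\mu\rho$ and $|\Pi r|\ge\rho/K$. So the left side of (7.3) is at most
$$\varepsilon/2+CK^\xi(\mu+\mu^{-1}\rho^c).$$
Choosing $\mu$ small and then $T$ small proves (7.3).

Choose $b>0$ so that $E=\{|\nabla\theta_0|\ge b\}$ has measure $|E|>0$. Since $\theta_0\in H^1$,
$$\|\theta_0(\cdot+r)-\theta_0-r\cdot\nabla\theta_0\|_{L^2}=o(|r|).$$
Recall that $X_s$ is uniform and independent of $R_s$, and that $R_s/\rho$ is tight. Fix a sufficiently small $T\le t$. By (7.3), for each small $\kappa$ there is $s\in[T/2,T]$ with
$$\mathbb P\big(X_s\in E,\ |\theta_0(Y_s)-\theta_0(X_s)|\le b\mu\rho/2\big)\le2\varepsilon .$$

By Markov's inequality, the conditional probability of this event given $V$ is at most $|E|/2$, except with probability $4\varepsilon/|E|$. On the other hand, $\mathbb P(X_s\in E\mid V)=|E|$. By (7.1) and the inequality $\mathcal D_\kappa(t)\ge\mathcal D_\kappa(s)$,
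$$\mathbb P\big(\mathcal D_\kappa(t)<|E|(b\mu\rho)^2/16\big)\le4\varepsilon/|E|$$
for all small $\kappa$. This proves the first statement of (b). The second follows from Fatou's lemma. ∎

## 8. Proof of Theorem 3

Work on one of the events $\Omega_0$. By Proposition 9 and Corollary 10(a), the martingales $M_{\lfloor tT/\tau\rfloor}/\rho$ are bounded in $L^4$. They are uniformly close to $R_{Tt}/\rho$, and their jumps tend to zero. Their predictable brackets differ by $o(1)$ from $\int_0^ta_U(R_{Ts}/\rho)\,ds$.

These brackets are tight with continuous limits. Hence the martingales are tight [JS, Theorem VI.4.13], and their limits are continuous. By uniform integrability, every limit $Z$ is, given $U$, a martingale with the stated bracket. Theorem 1 shows that $\Pi Z_t\ne0$ almost surely for each $t>0$. It remains to prove uniqueness in law for fixed $U\ne0$.

The matrix $a_U(r)$ depends only on $y=\Pi r$. It is homogeneous, and covariant under orthogonal maps of the range of $\Pi$. So it is smooth and elliptic on $\{y\ne0\}$, and the martingale problem is locally well posed there.

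By (6.1), the radial part of $y_t=\Pi Z_t$ has generator
$$Ds^\xi\Big(\partial_s^2+\frac{n+\xi-1}s\,\partial_s\Big).$$
Consequently, on each interval $[t_0,1]$ with $t_0>0$, the process $|y_t|^{2-\xi}$ is $(2-\xi)^2D/2$ times a squared Bessel process of dimension $2n/(2-\xi)>2$. In particular it never returns to zero. By continuity at $t=0$, it is that process started from zero.

By the skew-product decomposition, $\hat y$ is an independent spherical Brownian motion run with a constant multiple of the clock $\int|y_u|^{\xi-2}du$. For a Bessel process started from zero, this clock diverges at $u=0$ almost surely. Hence $\hat y_t$ is uniform and independent of $|y_t|$. The gamma law of the squared Bessel process now gives the stated density of $y_t$.

Finally, the law of $y_{t_0}$ determines that of $(Z_t-Z_{t_0})_{t\ge t_0}$. Letting $t_0\to0$ proves uniqueness. ∎

## 9. Proof of Theorem 4

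Now $\xi>2$ and $\xi'>2$. Take $\iota$ so small that $3\zeta\iota<\min(\xi/2,\xi'-1)-1$. Put $N=\sum_\ell N_\ell/\ell$, and define $N'$ similarly. By (3.3), $1_{\Omega_0}1_{\sigma\ge T}N$ has moments bounded uniformly in $\kappa$.

We claim that, for $T=1$, $N$ is bounded in probability as $\kappa\to0$. For $z\ge1$ this is immediate, since $\sigma=1$.

Let $z<1$, so that $h>1/2$ and $d\ge3$. Divide $[0,1]$ into $j$ equal intervals, and take $L=j^{2/5}$. The events $\Omega_0$ miss probability $O(L^{-d})=o(1/j)$. By (2.1), for every $p$,
$$\Big\|\sup_{s\le1/j}|V(s,X_s)-U|\Big\|_p\le C_p\big(j^{-9/20}+\kappa^{1/4}\big).$$
Hence $\limsup_{\kappa\to0}\mathbb P(\sigma<1/j)=o(1/j)$.

By (2.3), the same estimates hold on each of the $j$ intervals. So (3.3), with $T=1/j$, applies on all of them outside an event whose probability tends to zero as $\kappa\to0$ and then $j\to\infty$. The seminorms on $[0,1]$ are at most $C_j$ times the sum of those on the pieces. This proves the claim. The same holds for $N'$.

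Let $J\subset[0,1]$ be an interval of length at most $\delta$ with left endpoint $s$, and put $r=\sup_J|R|$. Use the first bound of (3.4) for $\ell<r$ and the second for $\ell\ge r$. On $J$ this gives
$$[R]_-\le\sqrt{2\kappa}\,[B'-B]_-+C\delta^{3\iota}(N+N')\,(r+[R]_-),\qquad r\le|R_s|+[R]_- .$$
Choose $\delta$ with $C\delta^{3\iota}(N+N')\le1/4$. Then
$$r\le2|R_s|+2\sqrt{2\kappa}\,[B'-B]_- .$$
Iterating over $\lceil1/\delta\rceil$ intervals shows that $\kappa^{-1/2}\sup_{[0,1]}|R|$ is bounded in probability.

Each of $N$ and $N'$ involves only one particle. By (2.3), the argument therefore repeats on every later unit interval. Finally, $f_k(t)\to0$ for each $k$, so (7.2) and dominated convergence give $\mathbb E\,\mathcal D_\kappa(t)\to0$. ∎
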